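# Perfect Partitions of Parallel Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** When $n$ participants meet in groups of size $k$, a round is a partition of the participants into groups. A schedule is a set of rounds in which every $t$ participants meet exactly once. Round robin tournaments, Kirkman triple systems, and Baranyai partitions are examples. We ask whether some collection of schedules uses every possible round exactly once. For fixed $2\le t\le k$ and large $n$, we show that such a collection exists whenever $n$ meets the divisibility conditions for a single schedule. In particular, the perfect matchings of every large complete graph of even order can be partitioned into 1-factorizations.

**Key words.** Perfect partition, large set, 1-factorization, resolvable Steiner system, Baranyai's theorem, integer flow.

**AMS subject classifications.** 05B05 (primary), 05A18, 05C70, 05D40 (secondary)

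## 1. Introduction

Many scheduling problems ask for repeated divisions of a set into groups of equal size, with no small subset placed together twice. A solution uses a tiny proportion of the available divisions. We ask whether all of the divisions can be sorted into solutions.

Formally, let $2\le t\le k$ and let $X$ be a set of $n$ *points*. A *block* is a $k$-subset of $X$, and it *covers* each of its $t$-subsets. A *factor*, or *parallel class*, is a partition of $X$ into blocks. A *resolution* is a set of factors whose blocks together cover every $t$-set exactly once. Its blocks therefore form a resolvable Steiner system $S(t,k,n)$. The total number of factors and the number in one resolution are
$$N=\frac{n!}{(k!)^{n/k}\,(n/k)!}\qquad\text{and}\qquad r=\binom{n-1}{t-1}\Big/\binom{k-1}{t-1}.$$
A resolution can exist only when $n$ is *admissible*, that is, when $k\mid n$ and $\binom{k-i}{t-i}\mid\binom{n-i}{t-i}$ for $0\le i<t$. Baranyai [1] proved that admissibility suffices when $t=k$, and Ray-Chaudhuri and Wilson [17] did so when $(t,k)=(2,3)$. Keevash [13] proved that it suffices for all fixed $t$ and $k$ when $n$ is large.

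A *perfect partition* $\mathrm{PP}(t,k,n)$ is a partition of the set of all $N$ factors into resolutions. The name comes from graphs. A graph has a perfect partition when its perfect matchings can be partitioned into 1-factorizations. Brualdi, Chiang, and Li [3] introduced this problem for regular bipartite graphs. Li, Soosiah, and Yu [14] state it for graphs in general and settle further small bipartite cases; see [8] for recent work. We treat complete graphs and their analogues among designs.

**Proposition 1.1.**

1. A $\mathrm{PP}(2,2,n)$ is a perfect partition of $K_n$.
2. A $\mathrm{PP}(k,k,n)$ is a partition of the perfect matchings of the complete $k$-uniform hypergraph on $n$ points into 1-factorizations.
3. A $\mathrm{PP}(2,3,n)$ is a set of Kirkman triple systems in which every partition of $X$ into triples is a parallel class of exactly one system.

*Proof.* When $t=k$, a block covers only itself, so a resolution is a 1-factorization. When $(t,k)=(2,3)$, a resolution is a Kirkman triple system. ∎

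Two related problems have been studied. A *large set* of designs partitions all blocks, rather than all factors. Large sets of Steiner systems exist for large orders that meet the divisibility conditions [13]. That theorem concerns polynomially many objects of bounded size, whereas here there are superexponentially many objects and each spans $X$. Closer to our problem, Bryant [4] and Zhao and Kang [20] partition all Hamilton cycles of a complete graph into Hamilton decompositions. We know of no pair $(t,k)$ for which a $\mathrm{PP}(t,k,n)$ had been found for infinitely many $n$. Our main result treats every pair.

**Theorem 1.2.** *For all integers $2\le t\le k$ there is an $n_0$ such that, for $n\ge n_0$, a $\mathrm{PP}(t,k,n)$ exists if and only if $n$ is admissible.*

Some lower bound on $n$ is needed. Any two of the six 1-factorizations of $K_6$ share a perfect matching [5], so no $\mathrm{PP}(2,2,6)$ exists.

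The paper is organized as follows. In Section 2 we group the factors of a resolution into *bricks*, each of which can be split into factors in many ways. This allows one brick to be used many times without repeating a factor. In Section 3 we determine the integer relations among bricks. In Section 4 we combine these relations with integer flows to absorb leftover factors. In Section 5 we split bricks so that nearly every factor is used, and in Section 6 we prove Theorem 1.2. Section 7 lists questions that remain.

The strategy is an instance of the absorbing method [18], and Section 4 plays the role of the omni-absorbers of [6]. Making a signed solution nonnegative by adding copies of a fixed one goes back to [10, 19]. Integer flows were used to partition set systems in [1, 2].

## 2. Bricks and plans

From now on $t$ and $k$ are fixed, and $n$ is large and admissible. Implied constants depend only on $t$ and $k$, and $\mathrm{poly}(n)$ means $n^{O(1)}$. We write $A+x$ for $A\cup\{x\}$. A collection of blocks, or of factors, is a *packing* if it covers no $t$-set twice.

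Choose $q_0\equiv n/k \pmod{5k}$ with $5k\le q_0<10k$. Divide $X$ into *cells*, one of order $q_0$ and the others of order $5k$, where a cell of order $q$ is a copy of $\mathbb Z_q\times\{1,\dots,k\}$. For $0\le a\le5$, let $F_a$ be the factor whose blocks in each cell are
$$\{(b+ai,\,i):1\le i\le k\},\qquad b\in\mathbb Z_q .$$
Because $q>5(k-1)$, blocks from different $F_a$ share at most one point. A *standard brick* is the image of $B_2=\{F_0,F_1\}$ or $B_3=\{F_0,F_1,F_2\}$ under a permutation of $X$. The map $(b,i)\mapsto(b+i,i)$ shows that any two or three consecutive $F_a$ form a standard brick.

Let $A,B$ be disjoint $(k-1)$-sets, and let $x,y$ be two further points. A set $H$ of factors *admits the switch* $(A,B;x,y)$ if

- $A+x$ and $B+y$ are blocks of one factor of $H$, and
- no other block of $H$ contains two points of $A\cup B\cup\{x,y\}$.

The switch removes these two blocks and inserts $A+y$ and $B+x$. It preserves the property that any two blocks share at most one point.

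A *brick* is a set of factors obtained from a standard brick by at most two switches. A *plan* is a resolution together with a partition of its factors into bricks.

Put $\delta=n^{-1/(3t)}$. A family $\mathcal F$ of subsets of $X$ is *thin* if, for every $T\subseteq X$, at most $\delta n$ points $x\notin T$ have $T+x\in\mathcal F$.

**Lemma 2.1.** *Let $\mathcal F$ be a thin family of sets of sizes between $2$ and $t$.*

1. *There are standard bricks of both sizes in which no block contains a member of $\mathcal F$.*
2. *For disjoint blocks $S,S'$, there is a standard brick of size two that has $S$ and $S'$ in one factor and in different cells, and in which no other block contains a member of $\mathcal F$.*

*Proof.* We use the local lemma for random permutations [15] in the following form. Suppose that each bad event prescribes the images of at most $k$ points. Suppose also that, for each point of the domain and each point of the range, the bad events involving it have total probability at most $1/(8k)$. Then some permutation avoids all bad events.

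In (1), take a standard brick and put $Z=\emptyset$. In (2), take one with $S,S'$ placed as required and put $Z=S\cup S'$. Permute $X\setminus Z$ at random. Consider the subsets $T$ of the remaining blocks with $|T|\ge2$. Each meets $Z$ in at most one point. The bad events are the assignments of images to $T\setminus Z$ that carry $T$ into $\mathcal F$.

By thinness, each $T$ is carried into $\mathcal F$ with probability $O(\delta)$, and each point of the domain lies in $O(1)$ sets $T$. Now fix a point of the range. Each of the $O(n)$ sets with $|T\setminus Z|\ge2$ contributes $O(\delta/n)$ to its total. Each of the $O(1)$ other sets contributes $O(1/n)$. So every total is $O(\delta)$. ∎

To complete packings we use a special case of Keevash's generalised partite decomposition theorem [13, Section 7]. Consider $t$-uniform hypergraphs whose vertices are split into a first and a second part. The *index* of a vertex set is the pair of sizes of its intersections with the parts. Its *degree vector* lists, for each index, the number of edges of that index containing it.

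**Theorem 2.2 (Keevash).** *For each such hypergraph $F$ and each $a>0$, there is an $\varepsilon>0$ for which the following holds when $n$ is large. Let $X,Y$ be parts with sizes between $an$ and $n$. Form $G$ from all $t$-sets having the index of an edge of $F$, by deleting a family in which every $(t-1)$-set lies in at most $\varepsilon n$ members. Suppose that the degree vector of every set in $G$ is an integer combination of degree vectors in $F$ of sets of the same index. Then the edges of $G$ can be partitioned into copies of $F$ that respect the parts.*

The use of the second part to record parallel classes in the next proof is also from [13].

**Lemma 2.3.** *Every packing of at most $n^{2/3}$ factors can be extended to a resolution by adding standard bricks.*

*Proof.* Let $r'$ be the number of factors to be added. Let $y$ be the largest integer for which $\nu=\binom y{t-1}$ satisfies $2\nu\le r'-2$. Then $y=\Theta(n)$, $y\le n$, and $2\le r'-2\nu=O(n^{t-2})$.

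We first add standard bricks having $r'-2\nu$ factors in all. We then add $\nu$ *special cells*, each a copy of the restriction of $B_2$ to its cell of order $q_0$. These additions use $O(n^{t-1})$ blocks. Put $L_i=n^{t-1-i+i/(2t)}$. For $1\le i<t$, call an $i$-set *heavy* if it lies in at least $L_i$ of the blocks added so far. At each step we avoid the family $\mathcal F$ of heavy sets and covered $t$-sets.

As long as we do so, every $i$-set lies in $O(L_i)$ added blocks, for $0\le i<t$. Hence an $(i-1)$-set lies in $O(L_{i-1}/L_i)=O(n^{1-1/(2t)})$ heavy $i$-sets. A $(t-1)$-set lies in $O(n^{2/3})$ covered $t$-sets. Thus $\mathcal F$ is thin. No point becomes heavy while the bricks are added, so Lemma 2.1(1) supplies them. A randomly placed special cell avoids $\mathcal F$ with probability $1-O(\delta)$.

Let $Y$ be a set of $y$ new points. Label the special cells by the $(t-1)$-subsets of $Y$, using a random bijection. For $x\in X$ and a $(t-2)$-set $I\subseteq Y$, count the special cells that contain $x$ and whose label contains $I$. This count is hypergeometric with mean $O(n^{1/(2t)})$. So we can fix a labelling for which all of these counts are at most $\sqrt n$.

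The *inner* edges of $G$ are the uncovered $t$-subsets of $X$. Its *mixed* edges are the sets $J+x$, where $J$ is a label and $x\in X$ is outside the special cell labelled $J$. The first part of $F$ is a cell of order $5k$, and its second part is a $(t-1)$-set $J_0$. The inner edges of $F$ are the $t$-sets covered by $B_2$ in the cell. Its mixed edges are the sets $J_0+x$ for $x$ in the cell. The nonzero degree vectors in $F$, in the order (inner, mixed), are as follows.

| Index | Degree vector in $F$ |
|---|---|
| $(0,0)$ | $\big(10k\binom kt,\ 5k^2\big)$ |
| $(1,0)$ | $\big(2\binom{k-1}{t-1},\ 1\big)$ |
| $(i,0)$, $2\le i\le t$ | $\big(\binom{k-i}{t-i},\ 0\big)$ |
| $(0,j)$, $1\le j<t$ | $(0,\ 5k^2)$ |
| $(1,j)$, $1\le j<t$ | $(0,\ 1)$ |

Each degree vector in $G$ is a multiple of the corresponding row, and is zero for all other indices. Indeed, a point in $h$ special cells has $\nu-h$ times the second row. Summing over points, the empty set has $\nu(n-kq_0)/(5k^2)$ times the first row, and $5k^2\mid n-kq_0$. The same divisibility gives the fourth row. Admissibility gives the third, and the fifth imposes no condition.

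Apply Theorem 2.2. The copies of $F$ with second part $J$ partition the points outside the special cell labelled $J$. Together with that cell they form a standard brick. These $\nu$ bricks complete the resolution. ∎

## 3. Signed sums of plans

Let $\mathfrak B$ be the free abelian group on the bricks. We identify a plan with the sum of its bricks. Let $\mathfrak Z$ be the free abelian group on the blocks, and let $\partial:\mathfrak B\to\mathfrak Z$ send a brick to the sum of its blocks. In either group, $\|\cdot\|$ is the sum of the absolute values of the coefficients. An element of $\mathfrak Z$ is *balanced* if it covers all $t$-sets equally often, counting with signs. An element $\alpha\in\mathfrak B$ is balanced if $\partial\alpha$ is.

Write $\alpha\sim\beta$ when $\alpha-\beta$ is a signed sum of at most $\mathrm{poly}(n)$ plans. Each deduction below combines at most $\mathrm{poly}(n)$ earlier relations. Our aim is to show that, up to $\sim$, a brick depends linearly on its blocks.

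A *move* is a difference $H'-H$ of bricks, where $H'$ arises from $H$ by one switch. Every switch has a move, obtained by placing its two blocks in one factor and different cells of a standard brick.

Fix a prime $p$ with $2k<p<4k$. Identify $\{1,\dots,k-1\}\times\mathbb F_p$ with a subset of $X\setminus\{x,y\}$ in any way. For $s\in\{0,1,2\}$ and each of the $p^{t-1}$ polynomials $f$ over $\mathbb F_p$ of degree less than $t-1$, put
$$A^s_f=\{(z,\ f(z)+sz^{t-1}):1\le z\le k-1\}.$$
For fixed $s$, each $(t-1)$-set with distinct first coordinates lies in exactly one $A^s_f$. For $s\ne s'$ we have $|A^s_f\cap A^{s'}_{f'}|\le t-1$, and this intersection is empty when $f=f'$.

An *exchange* is a list of switches $(A^s_f,A^{s'}_{\pi(f)};x,y)$, one for each $f$. Here $s\ne s'$, and $\pi$ is any permutation of the polynomials for which the paired sets are disjoint. The blocks removed by an exchange form a packing. The blocks inserted form a packing that covers the same $t$-sets.

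To *mount* some switches, we apply Lemma 2.1(2) to their pairs of removed blocks in turn. Each time, $\mathcal F$ consists of the $t$-sets covered by all blocks specified so far, including the removed blocks of all the switches. Whenever we do this, each point lies in $O(\sqrt n)$ specified blocks, so $\mathcal F$ is thin.

**Lemma 3.1.** *Moves with the same switch are equivalent under $\sim$. If one move is chosen for each switch of an exchange, their sum is equivalent to $0$.*

*Proof.* Let $H'-H$ and $G'-G$ have the switch $(A,B;x,y)$. Form an exchange with $\pi$ the identity, $A^0_0=A$, and $A^1_0=B$. Choose each further point so that it shares no block of $H$ or $G$ with $x$, $y$, or an earlier point of the exchange. Every block of $H$ or $G$, other than $A+x$ and $B+y$, then contains at most one point of the exchange.

With the blocks of $H$ and $G$ specified, mount the other switches. Let $\beta$ be the sum of the resulting moves. The new bricks form a packing with $H$, and Lemma 2.3 extends it to a plan. Performing every switch of the exchange gives another plan, so $H'-H+\beta\sim0$. Likewise $G'-G+\beta\sim0$, and the first statement follows.

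For the second statement, mount all switches of the exchange, extend to a plan, and perform the switches. This proves it for one choice of moves, and hence for every choice. ∎

Fix a move $[A,B;x,y]$ for each switch. Reversing a move gives
$$[B,A;x,y]\sim[A,B;y,x]\sim-[A,B;x,y].$$

**Lemma 3.2.** *Let $A,B,C$ be $(k-1)$-sets, $Z$ a $(k-2)$-set, and $x,y,z$ points. Each of the following holds when the sets and points named in it are pairwise disjoint.*

1. $[A,B;x,y]+[B,C;x,y]+[C,A;x,y]\sim0$.
2. $[A,B;x,y]+[A,B;y,z]+[A,B;z,x]\sim0$.
3. $[Z+z,B;x,y]+[Z+y,B;z,x]+[Z+x,B;y,z]\sim0$.

*Proof.*

1. We suppress $x,y$ and call the sum $\kappa(A,B,C)$. Because $p>2k$, some constant polynomial $a$ makes $A^0_0,A^0_a,A^1_0,A^1_a$ pairwise disjoint. Compare the exchange in which $\pi$ is the identity with the one in which $\pi$ transposes $0$ and $a$. Lemma 3.1 gives
$$[A,B]+[A',C]\sim[A,C]+[A',B]$$
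for any four disjoint $(k-1)$-sets. Hence $\kappa(A,B,C)\sim\kappa(A',B,C)$. Replacing one entry at a time, all values of $\kappa$ are equivalent to a single element $\kappa$. Reversing a triple gives $2\kappa\sim0$. Adding the exchanges for $(s,s')=(0,1),(1,2),(2,0)$, with $\pi$ the identity, gives $p^{t-1}\kappa\sim0$. Since $p$ is odd, $\kappa\sim0$.

2. Place $A+x$, $B+y$, $C+z$ in one factor and three different cells of a standard brick. Two sequences of two switches turn them into $A+y$, $B+z$, $C+x$. Thus
$$[A,B;x,y]+[B,C;x,z]\sim[A,C;x,z]+[A,B;z,y].$$
Now apply (1).

3. Place $Z+z+x$ and $B+y$ in one factor and different cells of a standard brick. The three switches, performed in the order listed, restore the brick. ∎

**Lemma 3.3.** *There is a homomorphism $\phi:\mathfrak Z\to\mathfrak B$, with $\|\phi(S)\|=O(1)$ for every block $S$, such that $\mu\sim\phi(\partial\mu)$ for every move $\mu$.*

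*Proof.* For each pair $\{x,y\}$, fix a $(k-1)$-set $R$ avoiding it. For a $(k-1)$-set $A$ avoiding the pair, put
$$\psi(A;x,y)=[A,C;x,y]+[C,R;x,y],$$
where $C$ is disjoint from $A\cup R\cup\{x,y\}$. By Lemma 3.2(1), disjoint choices of $C$ give equivalent values, and hence so do any two choices. It follows that
$$\psi(A;y,x)\sim-\psi(A;x,y),\qquad [A,B;x,y]\sim\psi(A;x,y)-\psi(B;x,y).\tag{3.1}$$

By Lemma 3.2(2), the sum $\tau(x,y,z)=\psi(A;x,y)+\psi(A;y,z)+\psi(A;z,x)$ is independent of $A$ up to $\sim$. Fix a point $o$. Using one set $A$ for all four terms, we have
$$\tau(x,y,z)\sim\tau(o,x,y)+\tau(o,y,z)+\tau(o,z,x)$$
when $o\notin\{x,y,z\}$. Subtract $\tau(o,x,y)$ from $\psi(A;x,y)$ whenever $o\notin\{x,y\}$. Then (3.1) still holds, and the new sums $\tau$ are all equivalent to $0$.

Call two blocks adjacent when they share $k-1$ points. Give the step from $A+x$ to $A+y$ the weight $\psi(A;x,y)$. A triangle of three blocks with $k-1$ common points has weight equivalent to $0$, as just shown. So does a triangle of three blocks inside a $(k+1)$-set, by Lemma 3.2(3), (3.1), and the previous sentence.

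A closed walk of bounded length can be contracted using $O(1)$ such triangles. To eliminate a point $z$, first replace each step $S,S'$ with $z\in S\cap S'$ by $S,\ (S\cup S')\setminus\{z\},\ S'$. Each remaining visit to a block $S$ containing $z$ lies between two blocks that avoid $z$ and contain $S\setminus\{z\}$. These two blocks are equal or form a triangle with $S$, so the visit can be deleted. No new point is introduced, and we repeat.

Fix a block $S_0$, and let $\phi(S)$ be the weight of a shortest walk from $S_0$ to $S$. Then $\psi(A;x,y)\sim\phi(A+y)-\phi(A+x)$. The lemma follows from (3.1) and Lemma 3.1. ∎

**Lemma 3.4.** *Every brick differs from $B_2$ or $B_3$ by a sum of $O(n)$ moves. Moreover, there is a homomorphism $\Phi:\mathfrak Z\to\mathfrak B$, with $\|\Phi(S)\|=O(n)$ for every block $S$, such that $H\sim\Phi(\partial H)$ for every brick $H$.*

*Proof.* Two points in different cells of a standard brick can be transposed by one switch in each factor. Two points in the same cell can be transposed by three such transpositions. This proves the first statement.

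Put $\theta(\alpha)=\alpha-\phi(\partial\alpha)$ and $\theta_s=\theta(B_s)$. By Lemma 3.3, $\theta(H)\sim\theta_s$ for every brick $H$ of size $s$. Extend $F_0,\dots,F_5$ to a resolution by Lemma 2.3. These six factors can be grouped into three standard bricks or into two. Comparing the two plans gives $3\theta_2\sim2\theta_3$. Hence $\theta_s\sim s(\theta_3-\theta_2)$ for $s\in\{2,3\}$.

Define $\Phi(S)=\phi(S)+\theta_3-\theta_2$ when $o\in S$, and $\Phi(S)=\phi(S)$ otherwise. A brick $H$ of size $s$ has exactly $s$ blocks through $o$. So $\Phi(\partial H)\sim\phi(\partial H)+\theta(H)=H$. ∎

Next we treat balanced elements of $\mathfrak Z$. Write sets as squarefree monomials. An *$s$-pod* on $\ell$-sets is a product
$$(x_1-y_1)\cdots(x_{s+1}-y_{s+1})\,x_{s+2}\cdots x_\ell$$
in distinct points. Let $0\le s<\ell$ and $|W|>\ell+s$. Graver and Jurkat [10] proved that the $s$-pods in $W$ generate all integer combinations of $\ell$-subsets of $W$ in which every $s$-set is contained zero times.

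**Lemma 3.5.** *There is a set $\mathcal Q$ of $\mathrm{poly}(n)$ plans such that every balanced $\zeta\in\mathfrak Z$ equals $\partial\beta$, for some signed sum $\beta$ of at most $\mathrm{poly}(n)\|\zeta\|$ members of $\mathcal Q$.*

*Proof.* Fix a plan $P_0$ and place it in $\mathcal Q$. After subtracting a multiple of $\partial P_0$, we may assume that $\zeta$ covers every $t$-set zero times. If $t=k$ then $\zeta=0$, so assume that $t<k$.

We claim that $\zeta$ is a signed sum of $O(\|\zeta\|)$ $t$-pods. Fix a set $W$ of $3k$ points. For $j=k,k-1,\dots,0$ in turn, we cancel the blocks having $j$ points outside $W$, introducing only blocks with fewer.

- If $j>t$, cancel each such block $S$ by a pod with $x_1,\dots,x_{t+1}\in S\setminus W$ and $y_1,\dots,y_{t+1}\in W\setminus S$.
- If $j\le t$, fix a $j$-set $J$ outside $W$. The blocks containing $J$ induce a combination of $(k-j)$-subsets of $W$ in which every $(t-j)$-set is contained zero times. Write it as a signed sum of $(t-j)$-pods in $W$. Multiply each by $\prod_{x\in J}(x-y_x)$, where the $y_x\in W$ are distinct points that it does not use, and subtract.

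Since $|W|$ is fixed, the number of pods used in a round is at most a constant times the current norm. This proves the claim.

Choose a block $S$ of $P_0$ and points $x_1,\dots,x_{t+1}\in S$. Then choose $y_1,\dots,y_{t+1}$ in turn, each outside the $O(1)$ blocks of $P_0$ that contain $t$ points chosen earlier. Now $S$ is the only block of $P_0$ that meets every pair $\{x_i,y_i\}$. Every other block is fixed by one of the commuting transpositions $(x_i\,y_i)$. Therefore
$$\partial\Big(\prod_{i=1}^{t+1}\big(1-(x_i\,y_i)\big)P_0\Big)$$
is a $t$-pod. By relabelling, each $t$-pod arises in this way from $2^{t+1}$ plans. Place all of these plans in $\mathcal Q$. ∎

## 4. Absorbing leftover factors

Put $c=\lceil\sqrt n\,\rceil$. We first find a small supply of bricks that can complete any one of many factors.

**Lemma 4.1.** *There are a set $\mathcal L$ of $2^c$ factors and a set $\mathcal E$ of $\mathrm{poly}(n)$ bricks such that every factor in $\mathcal L$ can be extended to a resolution by adding bricks from $\mathcal E$.*

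*Proof.* Fix a factor $w$. Choose $c$ exchanges on disjoint sets of points, so that the first switch of each removes two blocks of $w$. Place every other point of these exchanges in a block of $w$ of its own. The blocks removed by the remaining switches form a packing with $w$.

With the blocks of $w$ specified, mount these remaining switches. We obtain a packing of $O(c)$ factors, which we extend by Lemma 2.3. Performing any subset of the exchanges yields a resolution. Let $\mathcal L$ consist of the $2^c$ factors into which $w$ is turned. Let $\mathcal E$ consist of the added bricks, including both states of each mounted brick. ∎

We use many relabelled copies of $\mathcal E$, one at each vertex of a cube. The bricks taken from one copy need not be balanced. Integer flows allow us to correct this using only relations between neighbouring copies. For $u\in\{0,1\}^d$, let $u^1,\dots,u^d$ be its neighbours in the cube.

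**Lemma 4.2.** *There is a $K=\mathrm{poly}(n)$ and, for $1\le d\le n^2$ and permutations $h_1,\dots,h_d$ of $X$, a list $\mathcal P(h_1,\dots,h_d)$ of $K$ plans, with the following property. Given permutations $g_u$ for $u\in\{0,1\}^d$, put*
$$\mathcal P_u=g_u\,\mathcal P(g_u^{-1}g_{u^1},\dots,g_u^{-1}g_{u^d}).$$
*Let $b\ge1$. For each $u$, let $\alpha_u\in\mathfrak B$ be supported on $g_u\mathcal E$, with $\|\alpha_u\|\le b$. If $\sum_u\alpha_u$ is balanced, then*
$$\sum_u\alpha_u=\sum_u\sum_{P\in\mathcal P_u}z_{u,P}\,P$$
*for integers with $|z_{u,P}|\le\mathrm{poly}(n)\,b$.*

*Proof.* Let $\mathcal H$ consist of the bricks in $\mathcal E$, the bricks $B_2$ and $B_3$, the bricks of the fixed moves $[A,B;x,y]$, and the bricks of the plans in $\mathcal Q$. Then $|\mathcal H|=\mathrm{poly}(n)$. Let $\mathcal P(h_1,\dots,h_d)$ consist of $\mathcal Q$ and the plans that witness $H\sim\Phi(\partial H)$ for all $H\in\mathcal H\cup h_1\mathcal H\cup\dots\cup h_d\mathcal H$. Repeat plans to make its length exactly $K$.

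Call $\alpha$ *local at $u$* if it is supported on $g_u\mathcal H\cup g_{u^1}\mathcal H\cup\dots\cup g_{u^d}\mathcal H$. We claim that a balanced $\alpha$ that is local at $u$ is a signed sum of at most $\mathrm{poly}(n)\|\alpha\|$ members of $\mathcal P_u$. By relabelling, we may take $g_u$ to be the identity. Lemma 3.5 gives a signed sum $\beta$ of members of $\mathcal Q$ with $\partial\beta=\partial\alpha$. Then $\alpha-\beta\sim\Phi(0)=0$, with all witnesses in $\mathcal P_u$. This proves the claim.

It remains to rewrite $\sum_u\alpha_u$ as a sum of balanced local elements. By Lemma 3.5, $\sum_u\partial\alpha_u=\partial\beta$ for a signed sum $\beta$ of at most $\mathrm{poly}(n)2^db$ plans. Share these plans evenly among the vertices, so that $\beta=\sum_u\beta_u$. The elements $\zeta_u=\partial(\alpha_u-\beta_u)$ sum to zero. Their coefficients are bounded in absolute value by an integer $b'=\mathrm{poly}(n)\,b$.

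A set $U$ of at most half of the vertices of the cube has at least $|U|$ edges leaving it [11]. So, for each block, its coefficients in the $\zeta_u$ form a system of supplies and demands that meets the cut condition for edge capacities $b'$. Apply the integer flow theorem [9] to each block. We obtain $f_{uv}=-f_{vu}\in\mathfrak Z$ for adjacent $u,v$, with coefficients bounded by $b'$, such that $\sum_vf_{uv}=\zeta_u$.

For each edge $uv$, let $u$ be its end of even weight. By the first statement of Lemma 3.4 and relabelling, there is a $\gamma_{uv}$ supported on $g_u\mathcal H$ with
$$\partial\gamma_{uv}=\partial\Phi(f_{uv})\qquad\text{and}\qquad\|\gamma_{uv}\|\le\mathrm{poly}(n)\,b.$$
Set $\gamma_{vu}=-\gamma_{uv}$. For every vertex $u$, put $\alpha'_u=\alpha_u-\sum_v\gamma_{uv}$. Then $\alpha'_u$ is local at $u$, and $\sum_u\alpha'_u=\sum_u\alpha_u$.

Finally, $\partial\alpha'_u=\partial(\alpha_u-\Phi(\zeta_u))$. By Lemma 3.4, $\alpha_u-\Phi(\zeta_u)$ differs from $\beta_u$ by a signed sum of plans. Hence $\alpha'_u$ is balanced, and the claim applies to it. ∎

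## 5. Splitting bricks into distinct factors

A *splitting* of a brick is a set of factors having the same blocks as the brick. Replacing the bricks of a resolution by splittings gives another resolution.

The blocks of a standard brick form a hypergraph with $\Omega(n)$ components, and a switch reduces this number by at most one. For each brick, divide the components into $c$ nonempty groups. Given $(\pi_1,\dots,\pi_c)\in S_3^c$, permute the factors on the $i$th group by $\pi_i$. For a brick of size two, interchange them when $\pi_i$ is odd. This lists $6^c$ splittings, with repetition. Any one factor occurs in at most $3\cdot3^c$ of them.

Choose $d$ so that
$$D=\frac{2^dKr\,6^c}{N}\qquad\text{satisfies}\qquad \frac{5^c}4<D\le\frac{5^c}2 .$$
Since $2^{\Omega(n)}\le N\le n^n$, we have $1\le d\le n^2$. Put $\Delta=(1+0.9^c)D$ and $\lambda=2^{d+c}/N$. Then $\Delta\le5^c$ and $\lambda\ge(5/3)^c/\mathrm{poly}(n)$.

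Given permutations $g_u$, a *slot* is an occurrence of a brick in an entry of one of the lists $\mathcal P_u$. Form a hypergraph $\Gamma$ on the set of all factors, whose edges are the $6^c$ listed splittings of each slot.

**Lemma 5.1.** *The permutations $g_u$ can be chosen so that*

1. *every factor has degree $(1\pm0.9^c)D$ in $\Gamma$;*
2. *every two factors lie together in at most $\Delta^{0.9}$ edges; and*
3. *every factor lies in $g_u\mathcal L$ for at least $\lambda/2$ vertices $u$.*

*Proof.* Choose the $g_u$ independently and uniformly. We make the division of components into groups in the list $\mathcal P(g_u^{-1}g_{u^1},\dots,g_u^{-1}g_{u^d})$, and then apply $g_u$. Because $g_u$ is independent of this list, every factor has expected degree $D$.

Two factors $v,w$ in one edge have no common block. So we can choose $c$ pairs of points, each inside a block of $v$, whose $2c$ points lie in distinct blocks of $w$. Transposing subsets of these pairs fixes $v$ and gives $2^c$ distinct images of $w$. By symmetry, the expected number of edges containing both $v$ and $w$ is at most $2D/2^c\le2.5^c$.

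We use the Chernoff bound in the following form. If $Y$ is a sum of independent variables in $[0,T]$, and $\mathbb EY\le M$, then
$$\Pr(|Y-\mathbb EY|\ge a)\le2e^{-a^2/(3MT)}\qquad\text{for }0<a\le M.\tag{5.1}$$
Colour the cube with $d^2+1$ colours so that vertices of one colour are at distance at least three. The lists $\mathcal P_u$ of one colour are independent. Each contributes at most $T=3K\cdot3^c$ to any degree. Apply (5.1) to each colour separately.

For (1), take $M=D$ and $a=0.9^cD/(d^2+1)$. For (2), take $M=3.5^c$ and $a=M/(d^2+1)$, noting that $2\cdot3.5^c\le\Delta^{0.9}$. For (3), the count is a sum of independent indicators with mean $\lambda$. Every failure probability is at most $\exp(-1.1^c)$, and there are at most $\mathrm{poly}(n)N^2$ events. ∎

We need the following case of a theorem of Ehard, Glock, and Joos [7, Theorem 1.2].

**Theorem 5.2.** *Let $\varepsilon=1/8000$ and let $\Delta$ be large. Consider a $4$-uniform hypergraph with edge set $E$, degrees at most $\Delta$, pair degrees at most $\Delta^{0.9}$, and $|E|\le\exp(\Delta^{\varepsilon^2})$. Let at most $\exp(\Delta^{\varepsilon^2})$ nonnegative weight functions $\omega$ on $E$ be given, each with $\omega(E)\ge\Delta^{1.1}\max_e\omega(e)$. Then there is a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\varepsilon})\,\omega(E)/\Delta$ for all of them.*

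Fix permutations as in Lemma 5.1. Put $\eta=\Delta^{-1/8000}$, $R=6^c/\Delta$, and $R'=\lceil(1-\eta)R\rceil$. Note that $\eta\ge0.9^c$, that $\eta R\ge1$, and that $\eta\,\mathrm{poly}(n)\to0$.

**Lemma 5.3.** *We can select $R'$ splittings for every slot so that no factor is used twice, and each set $g_u\mathcal L$ has at most $7\eta2^c$ unused factors.*

*Proof.* Enlarge each edge of $\Gamma$ to size four with new vertices of its own. This also makes the edges distinct. For each slot, take as a weight function the indicator of its edges, which has total $6^c\ge\Delta^{1.1}$. For each $u$, take $\omega(e)=|e\cap g_u\mathcal L|$, which has total at least $(1-0.9^c)D2^c\ge3\Delta^{1.1}$. The numbers of edges and of weight functions are at most $\exp(\mathrm{poly}(n))$.

Theorem 5.2 gives a matching with $(1\pm\eta)R$ edges from every slot. It misses at most $3\eta2^c$ factors of each $g_u\mathcal L$.

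In each slot, keep a random set of exactly $R'$ of these edges. An edge is discarded with probability at most $2\eta$. The bound (5.1) also holds for sampling without replacement [12]. Taking $M=a=2\eta2^c$ and $T=3$, we find a choice that releases at most $4\eta2^c$ further factors from each $g_u\mathcal L$. ∎

## 6. Proof of the main result

*Proof of Theorem 1.2.* Admissibility is necessary for a single resolution. So let $n$ be large and admissible. Select splittings by Lemma 5.3, and let $\mathcal U$ be the set of unused factors.

Divide each $v\in\mathcal U$ equally among the vertices $u$ with $v\in g_u\mathcal L$. By Lemmas 5.1(3) and 5.3, each vertex receives total weight at most
$$\frac{7\eta2^c}{\lambda/2}=\frac{14\,\eta Kr\,6^c}{D}\le28\,\eta KrR.$$
By the integer flow theorem, we can instead assign each $v$ to a single such vertex, with at most $29\eta KrR$ factors assigned to any vertex.

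If $v$ is assigned to $u$, then Lemma 4.1 extends $v$ to a resolution by bricks from $g_u\mathcal E$. Let $E_v$ be the sum of these bricks. Let $\alpha_u$ be the sum of the $E_v$ over the factors assigned to $u$. Then $\|\alpha_u\|\le29\eta Kr^2R$.

The set of all factors covers all $t$-sets equally often. So does the set of used factors, because it has the same blocks as $R'$ copies of each listed plan. The same is therefore true of $\mathcal U$. Each $v$ together with $E_v$ covers every $t$-set once, so $\sum_u\alpha_u$ is balanced.

Lemma 4.2 now gives integers with $|z_{u,P}|\le\mathrm{poly}(n)\,\eta R\le R'$ such that
$$\sum_u\sum_{P\in\mathcal P_u}R'\,P\;=\;\sum_{v\in\mathcal U}E_v\;+\;\sum_u\sum_{P\in\mathcal P_u}(R'-z_{u,P})\,P .$$
All coefficients are nonnegative, so this is an equality of multisets of bricks. Each copy of a brick on the left has its own selected splitting. Transfer these splittings to the copies on the right. Each copy of a plan on the right then gives a resolution, and so does each $E_v$ together with $v$. Every used factor and every member of $\mathcal U$ lies in exactly one of these resolutions. They form a $\mathrm{PP}(t,k,n)$. ∎

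**Corollary 6.1.** *For all sufficiently large even $n$, the $(n-1)!!$ perfect matchings of $K_n$ can be partitioned into $(n-3)!!$ 1-factorizations. For each $k$, the same kind of partition exists for the complete $k$-uniform hypergraph on any sufficiently large multiple of $k$ points. For all sufficiently large $n\equiv3\pmod 6$, the partitions of an $n$-set into triples can be partitioned into Kirkman triple systems.*

## 7. Concluding remarks

The value of $n_0$ depends on the thresholds in Theorems 2.2 and 5.2, and we have not made it explicit. Small orders are therefore not covered. In particular, we do not know whether $K_6$ is the only complete graph of even order with no perfect partition.

We have also kept $k$ fixed, whereas Baranyai's theorem holds whenever $k\mid n$. A $\mathrm{PP}(k,k,2k)$ exists trivially, because all factors together form one resolution. It is natural to ask whether a $\mathrm{PP}(k,k,3k)$ exists for all large $k$. Our method does not apply there, because factors with three blocks cannot form bricks with many components.
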